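# Taxis without a Timetable: The Randomized $k$-Taxi Ratio Is Polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1990, Fiat, Rabani and Ravid described a generalization of the $k$-server problem in which $k$ taxis carry passengers through a metric space and pay only for the distance they drive empty. For deterministic algorithms, and against adaptive adversaries, the competitive ratio of this $k$-taxi problem is now known to be $2^{\Theta(k)}$. Against an oblivious adversary, the known bounds were $\Omega(\log^2 k)$ and $9^{k-1}$, so the ratio could have been polylogarithmic, polynomial or exponential. We show that it is polynomial. We give a randomized $O(k^8\log^3 k)$-competitive algorithm for every metric space. We also give an oblivious reduction from layered graph traversal, which yields a lower bound of $\Omega(k^2)$. The algorithm has two ingredients. One is a deterministic online rule that keeps only $O(k^2)$ possible taxi locations. The other is an $O(D^2\log n)$-competitive algorithm for chasing $n$-point sets whose distances occupy at most $D$ scales.

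## 1 Introduction

**Our results.** We prove that the randomized competitive ratio of the $k$-taxi problem is $k^{\Theta(1)}$. Our upper bound is $O(k^8\log^3k)$. It holds in every metric space and has no additive constant. The best previous bound depending only on $k$ was $9^{k-1}$, due to Coester, Huang and Poon [CHP26]. To our knowledge, no subexponential bound in terms of $k$ alone was known even for the line or for ultrametrics. Our lower bound is $\Omega(k^2)$. The best previous one was $\Omega(\log^2k)$, inherited from the $k$-server problem [BCR23] (see [CP26]).

**Problem definition.** There are $k\ge2$ taxis in a metric space $(M,d)$. A *configuration* is a multiset of $k$ points. In step $t=1,\dots,m$ the algorithm receives a request $(a_t,b_t)\in M^2$. It moves the taxis to a configuration containing $a_t$ and pays the total distance moved. One taxi at $a_t$ is then relocated to $b_t$ for free. We write $\mathrm{opt}$ for the least cost of serving the sequence offline from the same initial configuration.

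A randomized algorithm is $C$-competitive if its expected cost on every fixed request sequence is at most $C\cdot\mathrm{opt}$, plus a constant that does not depend on the sequence. Thus the adversary is oblivious.

We also use *set chasing*. Here a single server starts at a point $x_0$. In step $t$ it receives a finite nonempty set $S_t$, moves to a point of $S_t$, and pays the distance moved. Chasing sets of cardinality at most $k$ is equivalent to traversing layered graphs of width $k$ [PY91, FFK+98].

### 1.1 Motivation and past work

The $k$-taxi problem was proposed by Karloff and appeared in [FRR90]. The version above is sometimes called the *hard* one. If rides are charged too, the problem has the same competitive ratio as the $k$-server problem [CK19].

Coester and Koutsoupias [CK19] gave a $(2^k-1)$-competitive algorithm for hierarchically separated trees and showed that it is optimal against adaptive online adversaries. Tree embeddings then give $O(2^k\log|M|)$ for finite spaces; see [CH26] for a version that uses online embeddings. Other algorithms improve the dependence on $k$ but depend on $|M|$ or on the aspect ratio $\Delta$ [BBCS21, BCN23, GKP24]. In particular, Gupta, Kumar and Panigrahi [GKP24] achieve $O(\log^3\Delta\,\log^2(|M|k\Delta))$.

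For general spaces, even finiteness of the ratio was known only for $k\le3$ [CK19, CP26] until recently. Then [CHP26] obtained $9^{k-1}$ against adaptive online adversaries and $81^{k-1}$ deterministically. By the lower bound of [CK19], no argument that tolerates an adaptive adversary can give a subexponential ratio.

**Connections with other problems.** The case $a_t=b_t$ is the $k$-server problem [MMS90]. Recent preprints show that its deterministic ratio is $k$ [CKZ26] and that its randomized ratio is $O(\log^2k)$ [OAI26], the latter matching [BCR23].

For chasing $k$-point sets, the deterministic ratio is $\Theta(2^k)$ [FFK+98, CT26]. Ramesh [Ram93] gave the first polynomial randomized bound, $O(k^{13})$. Bubeck, Coester and Rabani determined the randomized ratio to be $\Theta(k^2)$ [BCR22, BCR23].

A reduction from set chasing to $k$-taxi is given in [CK19]. As noted in [CT26], it chooses requests according to the algorithm's moves, so it gives no lower bound against oblivious adversaries.

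### 1.2 Our methods

We view the $k$-taxi problem as set chasing in the space of configurations. This raises two difficulties. The number of relevant configurations is not bounded by any function of $k$. And even if the taxis are confined to $\mathrm{poly}(k)$ locations, there are exponentially many configurations, so the bound of [BCR22] is exponential.

**Sets with few scales.** A *halving sequence* of a finite set $S$ is a sequence $d_1,\dots,d_q$ of positive distances between points of $S$ with $d_{i+1}\le d_i/2$. We say that $S$ has at most $D$ *scales* if its halving sequences have length at most $D$. The scales may be arbitrarily far apart, and they may change from one request to the next. The following theorem handles the second difficulty.

**Theorem 1.** *Let $n\ge2$ and $D\ge1$. In every metric space there is a randomized algorithm for chasing sets with at most $n$ points and at most $D$ scales whose expected cost is $O(D^2\log n)$ times the optimum.*

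The algorithm runs multiplicative weights over copies of itself, and $D$ bounds the depth of the recursion. The view that depth matters more than cardinality comes from the evolving tree game of [BCR22]. Combining algorithms recursively, with a loss of $1+1/D$ per level, goes back to [BBBT97, BB00]. We switch between copies using the coupling of [GVW10]. The new part is a restart rule that keeps the depth bounded while the scales change.

**A short list of locations.** We identify a multiset of points with the sum of its Dirac masses. For a finitely supported signed measure $\mu$ of total mass zero, let
$$\|\mu\|=\sup\Big\{\sum_x f(x)\mu(x):\ f\colon M\to\mathbb R\text{ is 1-Lipschitz}\Big\}.$$
This is a norm. By linear programming duality, $\|C-C'\|$ is the least cost of moving from configuration $C$ to configuration $C'$.

Denote the initial taxi locations by $b_{1-k},\dots,b_0$. For a set $X$ of indices, let $[X]=\sum_{j\in X}\delta_{b_j}$. A *plan* is a sequence $X_0,\dots,X_m$ of $k$-element sets with $t\in X_t\subseteq\{1-k,\dots,t\}$. It describes a solution whose configuration after ride $t$ is $[X_t]$. Its cost is
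$$\sum_{t=1}^m\big\|[X_t]-\delta_{b_t}+\delta_{a_t}-[X_{t-1}]\big\|.\tag{1}$$
The next theorem handles the first difficulty.

**Theorem 2.** *There is a deterministic online algorithm that, after request $t$, outputs a set $A_t$ with $t\in A_t\subseteq\{1-k,\dots,t\}$ and $k\le|A_t|\le97k^2$, such that some plan with $X_t\subseteq A_t$ for all $t\ge1$ has cost $O(k^3)\cdot\mathrm{opt}$.*

The algorithm maintains a matching of pick-ups to earlier drop-offs that leaves $O(k^2)$ vertices unmatched. Its augmentation rule combines Raghvendra's net cost of a path [Rag16] with waiting times, as in matching with delays [EKW16]. Time is measured by an artificial clock. The main step is to bound this clock, which we do by comparison with a matching that pays a *concave* price for the number of taxis it keeps in use.

**The lower bound.** We adapt the classical view of $k$ servers on $k+1$ points as one moving hole. Free rides allow the adversary to move the $k+1$ points. This gives a short reduction, which we apply to the hard instances of [BCR23].

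**Theorem 3.** *If there is a $C$-competitive randomized $k$-taxi algorithm in a metric space, then there is a $C$-competitive randomized algorithm for chasing sets of cardinality at most $k$ in that space.*

Together these give our main result.

**Theorem 4.** *In every metric space there is a randomized $k$-taxi algorithm with expected cost $O(k^8\log^3k)\cdot\mathrm{opt}$. For every $k$ there is a metric space in which every randomized $k$-taxi algorithm has competitive ratio $\Omega(k^2)$.*

### 1.3 Organization

Sections 2 and 3 prove Theorems 1 and 2, and are independent of each other. Section 4 explains the main design choices. Section 5 contains the reductions in both directions and proves Theorems 3 and 4.

## 2 Chasing Sets with Few Scales

Let $S_0=\{x_0\}$, and let $S_1,S_2,\dots$ be sets with at most $n$ points and at most $D$ scales.

### 2.1 Additional notation

A *searcher* is a pair $\nu=(t_0,z)$ with $z\in S_{t_0}$. It is a copy of the algorithm that starts at $z$ at time $t_0$. Its work function on $S_t$ is given by
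$$w_{t_0}(x)=d(z,x),\qquad w_t(x)=\min_{x'\in S_{t-1}}\big(w_{t-1}(x')+d(x',x)\big)\quad(t>t_0).$$
Let $s_t=\min_{x\in S_t}w_t(x)$, let $z_t$ be a minimizer, and let $e_t(x)=w_t(x)-s_t$. We add a superscript when the searcher needs to be specified.

The function $w_t$ is 1-Lipschitz, $w_t(x)\ge d(z,x)$, and $s_t$ is nondecreasing. Let $t_0\le u\le t$. Splitting optimal paths at time $u$ gives
$$s_t-s_u=\min_{y\in S_u}\big(e_u(y)+s_t^{(u,y)}\big).\tag{2}$$
It also gives, for every $x\in S_t$, a point $x'\in S_u$ with
$$e_u(x')+d(x',x)\le e_t(x)+s_t-s_u.\tag{3}$$

Define the *spread* at time $t$ by
$$\rho_t=\max_{x,y\in S_t}\big(d(x,y)-2e_t(x)-2e_t(y)\big).$$
Taking $x=y=z_t$ shows that $\rho_t\ge0$.

**Lemma 5.** *The spread has the following properties.*

*(a) $\rho_t\le2s_t$.*

*(b) Some distance between points of $S_t$ lies in $[\rho_t,4s_t]$.*

*(c) $\rho_t\le\rho_u+4(s_t-s_u)$ for $t_0\le u\le t$.*

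*Proof.* Let $x,y$ attain $\rho_t$, and put $E=e_t(x)+e_t(y)$. We have $d(x,y)\le w_t(x)+w_t(y)=2s_t+E$, so $0\le\rho_t\le2s_t-E$. This proves (a). It also shows $E\le2s_t$, and therefore $\rho_t\le d(x,y)\le4s_t$, which is (b).

For (c), take $x',y'\in S_u$ as in (3). Then
$$d(x,y)\le\rho_u+2e_u(x')+2e_u(y')+d(x',x)+d(y',y)\le\rho_u+2E+4(s_t-s_u).\qquad\square$$

### 2.2 The algorithm

A searcher $(t_0,z)$ divides time into *epochs*, the first of which starts at $t_0$. For an epoch that starts at $u$, let
$$\beta_t=\tfrac18\min_{u\le t'\le t}\rho_{t'}.$$
The epoch consists of the times $t\ge u$ with $s_t-s_u\le\beta_t$. These form an interval containing $u$. The next epoch starts at the first time the inequality fails.

A point $y\in S_u$ is *alive* at time $t$ if
$$e_u(y)+s_t^{(u,y)}\le\beta_t.$$
A point that is alive at $t$ is alive throughout $[u,t]$. At every time of the epoch, a minimizer in (2) is alive.

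**Epoch with $\rho_u=0$.** The minimizer $z_u$ is unique and $\beta_t=0$. Hence $z_u$ is the only point that can be alive, and $s_t^{(u,z_u)}=0$ throughout the epoch. In particular $z_u\in S_t$. The searcher stays at $z_u$. By Lemma 5(a), the first epoch is of this type, and the searcher spends it at $z$.

**Epoch with $\rho_u>0$.** The searcher simulates the searchers $(u,y)$ for $y\in S_u$, using fresh random bits. We call them its *children*. Since $u>t_0$, this defines the behavior up to time $t$ by induction on $t-t_0$.

Let $L_t^y$ be the *expected* cost of child $(u,y)$ up to time $t$. This number is determined by the requests seen so far. Put
$$\eta=3D\rho_u,\qquad \omega_t(y)=\mathbf 1[y\text{ is alive at }t]\cdot e^{-L_t^y/\eta},\qquad Z_t=\sum_{y\in S_u}\omega_t(y).$$
The weights are nonincreasing in $t$, and $Z_t>0$ during the epoch.

The searcher always occupies the position of one child $y_t$, its *leader*. It draws $y_u$ from the distribution $\omega_u/Z_u$. At a later time $t$ of the epoch, it keeps the leader $y=y_{t-1}$ with probability $\omega_t(y)/\omega_{t-1}(y)$. Otherwise it redraws the leader from $\omega_t/Z_t$.

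By induction, a redraw at time $t$ has probability $1-Z_t/Z_{t-1}$, and
$$\Pr[y_t=y]=\frac{\omega_t(y)}{Z_{t-1}}+\Big(1-\frac{Z_t}{Z_{t-1}}\Big)\frac{\omega_t(y)}{Z_t}=\frac{\omega_t(y)}{Z_t}.$$
So the leader is always alive. The sequence of leaders is independent of the children's random bits.

The algorithm of Theorem 1 is the searcher $(0,x_0)$.

### 2.3 Competitive analysis

We first bound how far a searcher can stray.

**Lemma 6.** *At time $t$, the searcher $(t_0,z)$ is within distance $2s_t$ of $z$. During an epoch that starts at $u$, the searcher and all its alive children are within distance $\frac54\rho_u$ of $z_u$.*

*Proof.* We use induction on $t-t_0$. If $\rho_u=0$, the searcher is at $z_u$, and $d(z,z_u)\le s_u$.

Otherwise, let $x$ be the position of an alive child $(u,y)$. By induction $d(y,x)\le2s_t^{(u,y)}$. Since $\beta_t\le\rho_u/8\le s_u/4$,
$$d(z,x)\le s_u+e_u(y)+2s_t^{(u,y)}\le s_u+2\beta_t\le2s_t,$$
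$$d(z_u,x)\le\rho_u+2e_u(y)+2s_t^{(u,y)}\le\rho_u+2\beta_t\le\tfrac54\rho_u.$$
The searcher is at the position of one such child. $\square$

Next we bound the depth of the recursion. The *level* $\lambda_t$ of a searcher is the largest $q\ge0$ such that, for some $t'\in[t_0,t]$, the set $S_{t'}$ has a halving sequence of length $q$ with all terms at most $4s_{t'}$. The level is nondecreasing in $t$ and is at most $D$.

**Lemma 7.** *If the child $(u,y)$ is alive at time $t$, then $\lambda_t^{(u,y)}\le\lambda_t-1$.*

*Proof.* Children exist only if $\rho_u>0$, so $\lambda_t\ge1$ by Lemma 5(b). This settles the case where the child has level $0$.

Otherwise, consider a nonempty halving sequence of $S_{t'}$, for some $t'\in[u,t]$, whose terms are at most $4s_{t'}^{(u,y)}$. The child is alive at $t'$, so these terms are at most $4\beta_{t'}\le\rho_{t'}/2$. Prepending the distance from Lemma 5(b) gives a longer halving sequence with all terms at most $4s_{t'}$. $\square$

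#### 2.3.1 Between epochs

**Lemma 8.** *The sum of $\rho_u$ over all epochs that start at times $u\le t$ is at most $12s_t$. The moves made at these starting times cost at most $44s_t$ in total.*

*Proof.* Let $u<u'$ be consecutive starting times. There is $t'\in[u,u']$ with $\rho_{t'}<8(s_{u'}-s_u)$. Lemma 5(c) then gives $\rho_{u'}\le12(s_{u'}-s_u)$. As $\rho_{t_0}=0$, the first claim follows.

Apply (3) to $z_{u'}$ to obtain $x'\in S_u$. Then
$$d(z_u,z_{u'})\le\rho_u+2e_u(x')+d(x',z_{u'})\le\rho_u+2(s_{u'}-s_u).$$
By Lemma 6, the move at time $u'$ costs at most $\frac94\rho_u+\frac54\rho_{u'}+2(s_{u'}-s_u)$. The total is at most $\frac72\cdot12s_t+2s_t=44s_t$. $\square$

#### 2.3.2 Within an epoch

**Lemma 9.** *Consider an epoch that starts at $u$ and has $\rho_u>0$. If $y$ is alive at time $t$, then the expected cost of the moves at times $u+1,\dots,t$ is at most*
$$(1+1/D)L_t^y+3(D+1)\rho_u\ln n.$$

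*Proof.* We bound the move at time $i$ by a move between the positions of $y_{i-1}$ and $y_i$ at time $i-1$, followed by the step of child $y_i$.

Both children are alive at time $i-1$. By Lemma 6, the first part costs at most $3\rho_u$. It is needed with probability at most $1-Z_i/Z_{i-1}\le\ln(Z_{i-1}/Z_i)$.

By independence and Jensen's inequality, the expected cost of the second part is
$$\sum_{x\in S_u}\frac{\omega_i(x)}{Z_i}\big(L_i^x-L_{i-1}^x\big)\le\eta\ln\sum_{x\in S_u}\frac{\omega_i(x)}{Z_i}e^{(L_i^x-L_{i-1}^x)/\eta}\le\eta\ln\frac{Z_{i-1}}{Z_i}.$$
The total is therefore at most $(\eta+3\rho_u)\ln(Z_u/Z_t)$. The lemma follows from $Z_u\le n$, $Z_t\ge e^{-L_t^y/\eta}$ and $\eta=3D\rho_u$. $\square$

#### 2.3.3 Putting it together

**Proof of Theorem 1.** Let $c=36(D+1)\ln n+44$. Define $C_{-1}=0$ and $C_q=(1+1/D)C_{q-1}+c$. We show by induction on $q\ge0$ that a searcher with $\lambda_t\le q$ has expected cost at most $C_qs_t$ up to time $t$.

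An epoch with $\rho_u=0$ has no moves after its starting time. If $q=0$, all epochs up to time $t$ are of this type, by Lemma 5(b), and Lemma 8 proves the claim.

Now let $q\ge1$. Consider an epoch with $\rho_u>0$, and let $t'$ be its last time that is at most $t$. By (2), some $y$ is alive at $t'$ and has $s_{t'}^{(u,y)}\le s_{t'}-s_u$. Lemma 7 and the induction hypothesis give $L_{t'}^y\le C_{q-1}(s_{t'}-s_u)$.

Summing Lemma 9 over these epochs and using Lemma 8, the expected cost is at most
$$(1+1/D)C_{q-1}s_t+36(D+1)s_t\ln n+44s_t=C_qs_t.$$
Finally, $C_D\le e(D+1)c=O(D^2\log n)$, and $s_t^{(0,x_0)}$ is the offline optimum. $\square$

## 3 A Short List of Taxi Locations

### 3.1 Additional notation

Let $G_t$ be the bipartite graph whose sides are the *drop-offs* $1-k,\dots,t$ and the *pick-ups* $1,\dots,t$. It has an edge $(j,i)$ between drop-off $j$ and pick-up $i$ whenever $j<i$. The length of this edge is $d(b_j,a_i)$. For an edge set $E$, let $d(E)$ be its total length.

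Given a matching $Q$ in $G_t$, we call an unmatched pick-up *pending* and an unmatched drop-off *free*. Let $p(Q)$ be the number of pending pick-ups, so that $k+p(Q)$ drop-offs are free. The matching is *full* if $p(Q)=0$. Drop-off $t$ has no edges in $G_t$ and is always free.

Fix an optimal solution of the whole request sequence. Match each pick-up to the preceding drop-off of the taxi that serves it. This gives a full matching $Y$ in $G_m$ with $d(Y)\le\mathrm{opt}$. For every index $v$,
$$\big|\{(j,i)\in Y: j\le v<i\}\big|\le k,\tag{4}$$
because each taxi contributes at most one such edge.

We use the parameters
$$N=96k^2,\qquad B=13k,\qquad\varepsilon=\frac1{72k^2},\qquad H=6k.$$

### 3.2 The algorithm

The algorithm maintains a matching $Q$, initially empty, and a clock $\tau$, initially $0$. The vertices with index $j$ are stamped with the clock value $\sigma_j$ at their arrival, where $\sigma_j=0$ for $j\le0$. Their *age* is $\tau-\sigma_j$.

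A $Q$-augmenting path $P$ from a pending pick-up $i$ to a free drop-off $j$ is *admissible* if
$$(1+\varepsilon)\,d(P\setminus Q)\le d(P\cap Q)+B\big((\tau-\sigma_i)+(\tau-\sigma_j)\big).\tag{5}$$

When request $t$ arrives, the algorithm does the following.

1. Add pick-up $t$ and drop-off $t$ as unmatched vertices.
2. If $p(Q)=N+1$, run the clock until an admissible path first exists (possibly for zero time), and augment $Q$ along one such path.
3. Call the resulting matching $Q_t$, and output its set $A_t$ of free drop-offs.

Step 2 terminates. Indeed, $G_t$ has a full matching, so an augmenting path exists, and the right side of (5) grows without bound. We have $t\in A_t$ and $k\le|A_t|\le k+N\le97k^2$.

Let $T=\sigma_{m+1}$ be the final clock value. Let $I$ be the total length of the edges inserted into $Q$, counting repeated insertions separately.

### 3.3 Competitive analysis

We bound the cost of a plan in terms of $I$, then $I$ in terms of $T$, and finally $T$ in terms of $\mathrm{opt}$.

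#### 3.3.1 From matchings to a plan

**Lemma 10.** *Some plan with $X_t\subseteq A_t$ for all $t\ge1$ has cost at most $\mathrm{opt}+2I$.*

*Proof.* We go through stages $t=m,\dots,1$, maintaining a full matching $Y'$ in $G_t$. Initially $Y'=Y$.

In stage $t$, suppose that a drop-off $j\notin A_t$ is free in $Y'$. Let $(j,i)$ be its edge in $Q_t$, and let $(j',i)$ be the edge of $Y'$ at pick-up $i$. Replace $(j',i)$ by $(j,i)$ in $Y'$. Each such *swap* increases $|Y'\cap Q_t|$, so after finitely many swaps every free drop-off lies in $A_t$. Let $X_t$ be the set of free drop-offs at that point. End the stage by deleting the edge at pick-up $t$ and passing to $G_{t-1}$.

With $X_0=\{1-k,\dots,0\}$, these sets form a plan. We bound the $t$-th term of (1) by following the free set from $X_t$ to $X_{t-1}$:

- The configuration $[X_t]-\delta_{b_t}+\delta_{a_t}$ is turned into the configuration of free drop-offs in $G_{t-1}$ by moving one taxi along the deleted edge.
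- A swap moves one taxi from $b_j$ to $b_{j'}$. This costs at most the length of the inserted edge plus the length of the removed edge.

So the plan costs at most the total length inserted into $Y'$ plus the total length removed from it. Since $Y'$ starts as $Y$ and ends empty, this equals $d(Y)$ plus twice the total length inserted.

Charge an insertion of an edge $e$ in stage $t$ to the last insertion of $e$ into $Q$ at a request $t'\le t$. The edge $e$ belongs to each of $Q_{t'},\dots,Q_t$, so no swap in stages $t,\dots,t'$ removes it. Its pick-up has index at most $t'$, so it is not deleted before the end of stage $t'$ either. Hence each insertion into $Q$ is charged at most once, and the total length inserted into $Y'$ is at most $I$. $\square$

**Lemma 11.** $I\le B(2N+2+k)\,T/\varepsilon=O(k^5)\cdot T$.

*Proof.* Let $\Psi$ be $d(Q)$ plus $B$ times the sum of the ages of all unmatched vertices. This potential is nonnegative, starts at $0$, and does not change when a request arrives. While the clock runs, it grows at rate $B(2N+2+k)$. By (5), an augmentation along $P$ decreases it by at least $\varepsilon\,d(P\setminus Q)$. $\square$

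#### 3.3.2 The comparison matching

Call $\tau$ a *moment* if $\sigma_t<\tau<\sigma_{t+1}$ for some $t\in\{1,\dots,m\}$. All but finitely many points of $[0,T]$ are moments. At such a moment the graph is $G_t$, we have $p(Q)=N+1$, and no path is admissible.

For a matching $R$ and $\theta\ge0$, let
$$h_R(\theta)=\big|\{(j,i)\in R:\sigma_j\le\theta<\sigma_i\}\big|.$$
Stamps are nondecreasing in the index, so
$$h_R(\theta)=\#\{\text{matched drop-offs }j:\sigma_j\le\theta\}-\#\{\text{matched pick-ups }i:\sigma_i\le\theta\}.\tag{6}$$
By (4), $h_Y\le k$ everywhere.

For integers $h\ge0$, let $g(h)=\sum_{l=1}^h\big(H+\max\{H-l,0\}\big)$. The increments of $g$ lie in $[H,2H-1]$, and
$$g(h-1)+g(h+1)-2g(h)=-\mathbf 1[h<H]\qquad(h\ge1).\tag{7}$$
For a matching $R$ in $G_t$ and $\tau\ge\sigma_t$, define
$$F_{t,\tau}(R)=d(R)+\int_0^\tau g(h_R(\theta))\,d\theta+\frac14\sum_{i\text{ pending in }R}(\tau-\sigma_i).$$
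At a moment $\tau\in(\sigma_t,\sigma_{t+1})$, let $R_\tau$ be a minimizer of $F_{t,\tau}$. These matchings are used only in the analysis. On average they have few pending pick-ups.

**Lemma 12.** $\displaystyle\int_0^Tp(R_\tau)\,d\tau\le4\,\mathrm{opt}+48k^2T$.

*Proof.* Fix $R$ in $G_t$. We have $h_R(\theta)=0$ for $\theta\ge\sigma_t$, so $F_{t,\tau}(R)$ is affine in $\tau$ with slope $p(R)/4$. The minimum over $R$ is therefore continuous and piecewise affine, with derivative $p(R_\tau)/4$ at all but finitely many moments.

The minimum does not decrease when a request arrives. Indeed, deleting the edge at the new pick-up, if there is one, turns a matching in the new graph into a matching in the old graph without increasing any of the three terms.

The minimum starts at $0$. It ends at a value of at most
$$F_{m,T}(Y)\le\mathrm{opt}+g(k)T\le\mathrm{opt}+12k^2T.\qquad\square$$

#### 3.3.3 Calm moments

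Let $y_i$ be the length of the edge of $Y$ at pick-up $i$. A moment $\tau$ is *calm* if
$$\sum_{i:\ \tau-r\le\sigma_i\le\tau}y_i\le6k^2r\qquad\text{for all }r\ge0.$$
The next lemma is the one-sided Hardy–Littlewood maximal inequality.

**Lemma 13.** *The moments that are not calm have measure at most $\mathrm{opt}/(6k^2)$.*

*Proof.* Consider a queue that receives $y_i$ units of work at time $\sigma_i$ and works at rate $6k^2$ whenever it is nonempty. It is nonempty at every moment that is not calm. Its total busy time is $d(Y)/(6k^2)$. $\square$

**Lemma 14.** *Let $\tau\in(\sigma_t,\sigma_{t+1})$ be calm, let $R=R_\tau$, and let $v$ be a drop-off of $G_t$ of age $r$. Put $R^+=\{(j,i)\in R:i>v\}$. Then $d(R^+)\le18k^2r$, and $h_R<H$ on at least half of the interval $[\tau-r,\tau]$.*

*Proof.* We compare $R$ with
$$R'=(R\setminus R^+)\cup\{(j,i)\in Y:v\le j<i\le t\}.$$
This is a matching, because the edges of $R\setminus R^+$ use only pick-ups $i\le v$ and drop-offs $j<v$. It has the following properties.

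- Its edges from $Y$ have total length at most $6k^2r$, since $\tau$ is calm.
- We have $h_{R'}\le h_R$ on $[0,\tau-r)$, and $h_{R'}\le h_Y\le k$ on $[\tau-r,\tau]$.
- Among the pick-ups $i\le v$, the same ones are pending in $R$ and in $R'$. By (4), at most $k$ other pick-ups are pending in $R'$, and each has age at most $r$.

Optimality of $R$ and the bound $g(k)\le(2H-1)k$ now give
$$d(R^+)+\int_{\tau-r}^\tau g(h_R(\theta))\,d\theta\le\big(6k^2+g(k)+k/4\big)r\le18k^2r.$$
This proves the first claim. The second follows because $g(h)\ge H^2=36k^2$ whenever $h\ge H$. $\square$

The following lemma is the key step, and the only one that uses concavity.

**Lemma 15.** *At every calm moment $\tau$ we have $p(R_\tau)>N$.*

*Proof.* Let $R=R_\tau$, and suppose that $p(R)\le N<p(Q)$. Then $|R|>|Q|$, so some component $P$ of $Q\triangle R$ is a $Q$-augmenting path. Let its ends be pick-up $i$ and drop-off $j$. We show that $P$ is admissible, which is impossible while the clock runs.

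Let $v$ be the drop-off of smallest index on $P$, and let $r$ be its age. Every pick-up on $P$ has index larger than $v$. Thus all vertices of $P$ have age at most $r$, and $P\setminus Q\subseteq R^+$ in the notation of Lemma 14. In particular,
$$\varepsilon\,d(P\setminus Q)\le r/4.\tag{8}$$
Let $a\le r$ be the larger of the ages of $i$ and $j$.

Let $(v,u)$ be the edge of $R$ at $v$. When $P$ is traversed from $i$ to $j$, its $R$-edges are traversed from pick-up to drop-off, so $u$ comes immediately before $v$. Let $P_1$ be the subpath from $i$ to $v$, and let $P_2$ be the subpath from $u$ to $j$. Together they cover $P$, and their only common edge is $(v,u)$.

Both subpaths begin and end with $R$-edges. Hence $R_1=R\triangle P_1$ and $R_2=R\triangle P_2$ are matchings. They cover the same vertices as $R$, except that $R_1$ loses $i$ and $v$, and $R_2$ loses $u$ and $j$. By optimality,
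$$0\le F_{t,\tau}(R_1)+F_{t,\tau}(R_2)-2F_{t,\tau}(R).\tag{9}$$
We bound the contribution of each of the three terms of $F$ to (9).

The lengths contribute $d(P\cap Q)-d(P\setminus Q)-d(b_v,a_u)$. The pending pick-ups contribute at most $(a+r)/4$.

For the integrals, write $h=h_R(\theta)$. By (6),
$$h_{R_1}(\theta)=h-\mathbf 1[\sigma_v\le\theta<\sigma_i],\qquad h_{R_2}(\theta)=h+\mathbf 1[\sigma_u\le\theta]-\mathbf 1[\sigma_j\le\theta].$$
Let $\Gamma(\theta)=g(h_{R_1}(\theta))+g(h_{R_2}(\theta))-2g(h)$. There are three ranges.

- If $\theta<\tau-r$, then $\Gamma(\theta)=0$.
- If $\tau-r\le\theta<\tau-a$, then $h_{R_1}(\theta)=h-1\ge0$ and $h_{R_2}(\theta)\le h+1$. By (7), $\Gamma(\theta)\le-\mathbf 1[h<H]$.
- If $\tau-a\le\theta\le\tau$, then $h_{R_1}(\theta)\le h$ and $h_{R_2}(\theta)\le h+1$. So $\Gamma(\theta)\le2H-1\le2H-\mathbf 1[h<H]$.

By Lemma 14, $\int_0^\tau\Gamma\le2Ha-r/2$. Substituting the three bounds into (9) gives
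$$d(P\setminus Q)+r/4\le d(P\cap Q)+(2H+\tfrac14)a\le d(P\cap Q)+Ba.$$
Together with (8), this implies (5). $\square$

#### 3.3.4 Putting it together

**Proof of Theorem 2.** By Lemmas 12, 13 and 15,
$$96k^2\Big(T-\frac{\mathrm{opt}}{6k^2}\Big)\le\int_0^Tp(R_\tau)\,d\tau\le4\,\mathrm{opt}+48k^2T.$$
Hence $T\le5\,\mathrm{opt}/(12k^2)$. Lemma 11 gives $I=O(k^3)\cdot\mathrm{opt}$, and Lemma 10 provides the plan. $\square$

## 4 Derivation of the Restart Rule and the Concave Price

This section is motivation only, and no proof depends on it.

**The restart rule.** A searcher loses about $D\log n$ times the distance between its children in each epoch. Growth of the optimum has to pay for this loss. The diameter of $S_t$ is the wrong measure of that distance, because the adversary can add a distant point for free. The spread discounts points that are expensive to reach, and by Lemma 5(c) it grows only when the optimum does.

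The spread can, however, shrink for free. If the budget $\beta_t$ did not shrink with it, the recursion could fill up with levels whose scales are no longer present. Taking the running minimum ensures that all nested levels are witnessed by distances in the same set $S_t$.

**The concave price.** One would like to compare $Q$ directly with $Y$, since $Q\triangle Y$ contains many augmenting paths. The obstacle is a path that starts at a young pick-up, goes far into the past, and returns to a young drop-off. Such a path transfers one taxi retroactively between two streams of requests. If the taxi was equally useful in both streams, the path has net cost near zero but large length, and the ages of its ends cannot pay for it.

The quantity $h_R(\theta)$ counts the taxis that $R$ keeps in use at time $\theta$. Under a strictly concave price for this count, it is never optimal to give a taxi to exactly one of two such streams: giving one to both or to neither is better. These alternatives are $R_2$ and $R_1$ in Lemma 15. The matching $R_\tau$ may change wildly with $\tau$, but this is harmless, because only changes of $Q$ are paid for.

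## 5 Reductions and Applications

### 5.1 From $k$-taxi to set chasing

Configurations supported on few points have few scales.

**Lemma 16.** *Fix $K$ points of $M$ and an integer $L\ge2$. Let $S$ be a finite set of signed measures of equal total mass, with distance $\|\mu-\mu'\|$. Suppose that the difference of any two members of $S$ is a signed sum of at most $L$ Dirac masses at the fixed points. Then $S$ has $O(K\log L)$ scales.*

*Proof.* Let the differences $\mu_1,\dots,\mu_q$ realize a halving sequence. Then $\|\mu_l\|>\sum_{l'>l}\|\mu_{l'}\|$ for every $l$, so the $2^q$ subset sums of these measures are distinct.

Each subset sum is described by a vector in $\mathbb Z^K$ of $\ell_1$-norm at most $qL$. Therefore
$$2^q\le2^K\binom{K+qL}{K}\le\big(2e(1+Lq/K)\big)^K.$$
Taking $K$-th roots gives $2^{q/K}\le2e(1+Lq/K)$, so $q/K=O(\log L)$. $\square$

**Proof of the upper bound in Theorem 4.** We chase sets in the space of finitely supported signed measures on $M$ of total mass $k$, with distance $\|\mu-\mu'\|$. In this space a ride is a translation, and we subtract all rides so far. Define
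$$\varphi_t(X)=[X]-\sum_{i=1}^t(\delta_{b_i}-\delta_{a_i}).$$
Run the algorithm of Theorem 2. Starting from $\varphi_0(X_0)$, use the algorithm of Theorem 1 to chase the sets
$$S_t=\{\varphi_t(X):\ t\in X\subseteq A_t,\ |X|=k\}.$$
These sets are computed online and do not depend on any random choices.

The $t$-th term of (1) equals $\|\varphi_t(X_t)-\varphi_{t-1}(X_{t-1})\|$. So paths through the sets $S_t$ correspond to plans with $X_t\subseteq A_t$ of the same cost. By Theorem 2, the optimal path costs $O(k^3)\cdot\mathrm{opt}$.

When the chasing algorithm selects $\varphi_t(X_t)$, we move the taxis to $[X_t]-\delta_{b_t}+\delta_{a_t}$. This is a configuration containing $a_t$, because $t\in X_t$. After the ride the taxis are at $[X_t]$. Thus the taxis pay exactly what the chasing algorithm pays.

Each $S_t$ has at most $n=(97k^2)^k$ points. By Lemma 16, with $K\le97k^2$ and $L=2k$, it has at most $D=O(k^2\log k)$ scales. The expected cost is therefore
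$$O(D^2\log n)\cdot O(k^3)\cdot\mathrm{opt}=O(k^8\log^3k)\cdot\mathrm{opt}.\qquad\square$$

### 5.2 From set chasing to $k$-taxi

**Proof of Theorem 3.** Let $S_0=\{x_0\}$, and let $S_1,S_2,\dots$ be sets of at most $k$ points. Sums and differences below are multiset operations.

*Changing one point at a time.* We first convert the input, online, into a sequence of $k$-point multisets in which consecutive members differ by replacing one point. The first multiset consists of $k$ copies of $x_0$.

When $S_t$ arrives, the current multiset has support $S_{t-1}$. List all points of $S_t$ as $x_1,\dots,x_k$, with repetitions if needed. Let $x_i'\in S_{t-1}$ be the predecessor of $x_i$ on a cheapest path through $S_0,\dots,S_t$ that ends at $x_i$. We proceed in two phases.

1. Turn the current multiset into $\{x_1',\dots,x_k'\}$ one point at a time, leaving the intersection of the two multisets untouched. Every $x_i'$ is present throughout this phase.
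2. For $i=1,\dots,k$, replace $x_i'$ by $x_i$.

The support is now $S_t$, so a server that chases the multisets also chases the original sets. The optimum does not increase, since a cheapest path to $x_i$ can wait at $x_i'$ until the $i$-th replacement of the second phase.

*The rides.* Start all taxis at $x_0$. We maintain a multiset $W=U+f$ of $k+1$ points, where $U$ is the current multiset and $f$ is a spare point, initially $x_0$. Every ride $(a,b)$ will have $a\in W$, and it updates $W$ to $W-a+b$.

To replace a point $r$ of $U$ by a point $c$, issue the ride $(f,c)$ and then the ride $(r,r)$. The new spare point is $r$. The multiset $W-a$ equals $U$ for the first ride and $U-r+c$ for the second. The rides depend only on the set chasing input.

*The offline cost.* Represent a server at $x\in W$ by the taxi configuration $W-x$. Moving the server to $x'\in W$ corresponds to moving one taxi from $x'$ to $x$. If $x\in W-a$, then $W-x$ has a taxi at $a$. The ride $(a,b)$ is then free and preserves the representation. So the optimal taxi cost is at most the optimal chasing cost.

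*The online cost.* Run the taxi algorithm on these rides, and let $V$ be its configuration. We maintain a server position $x\in W$ and the potential $\Phi=\|V-(W-x)\|$, which is initially $0$. A paid move of the taxis increases $\Phi$ by at most its cost.

Suppose the algorithm has brought a taxi to the pick-up point $a$. If $x\in W-a$, the server stays. Otherwise $x=a$. In that case, take a minimum-cost matching between $V$ and $W-x$. Let $x'\in W-x=W-a$ be the partner of the taxi at $a$, and move the server to $x'$. This replaces $x'$ by $a$ in $W-x$, so $\Phi$ decreases by at least $d(x,x')$. The ride itself adds $\delta_b-\delta_a$ to both $V$ and $W-x$, and leaves $\Phi$ unchanged.

Thus the server chases all the multisets, and for every outcome of the random bits it pays at most what the taxis pay. $\square$

We now use the following published result.

**Theorem 17** (Bubeck, Coester and Rabani [BCR23]). *For every $k$ there is a metric space in which every randomized algorithm for chasing sets of cardinality at most $k$ has competitive ratio $\Omega(k^2)$ against an oblivious adversary.*

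**Proof of the lower bound in Theorem 4.** Apply Theorem 3 in the space given by Theorem 17. $\square$

## 6 Conclusion

The randomized competitive ratio of the $k$-taxi problem lies between $\Omega(k^2)$ and $O(k^8\log^3k)$. So randomization gives an exponential improvement over deterministic algorithms, while a polylogarithmic ratio, as for the $k$-server problem, is impossible.

We have not determined the exponent. Our upper bound loses $k^3$ in passing to a short list and about $k^5$ in chasing configurations on that list. The exponent of $D$ in Theorem 1 cannot be lowered: a $k$-point set has $O(k)$ scales by Lemma 16 with $L=2$, so a smaller exponent would contradict Theorem 17. Shortening the list in Theorem 2 is therefore a natural next step. We have also not considered running time, and we leave open whether a polynomial ratio can be achieved in polynomial time.
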